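\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\PGL}{\mathbf{PGL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\m}{\mathfrak m}
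\newcommand{\ve}{\varepsilon}

\begin{document}

\title{Generators of the stable Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Cayley transform $X\mapsto (I+X)^{-1}(I-X)$ is birational because its graph is given by equations that are linear in the source and linear in the target. We ask which Cremona transformations can be built from maps of this kind, and show that all of them can, once variables may be added. Over any field, every element of the stable Cremona group $\Cr_\infty$ is a product of three such bilinear maps. It is also a product of maps of degree at most $2$. Thus the theorem of {\sc Noether} and {\sc Castelnuovo}, which fails in each fixed dimension $n\geqslant 3$, holds stably. We also show that the commutator subgroup of $\Cr_\infty$ is simple and lies in every non-trivial normal subgroup.
\end{abstract}

\maketitle
\tableofcontents

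\section{\bf Introduction}

The Cremona group $\Cr_n$ consists of the birational self-maps of the affine space $\bbA^n$ over a field $k$. If $k$ is algebraically closed, a theorem of {\sc Noether} and {\sc Castelnuovo} \cite{Ca} says that $\Cr_2$ is generated by linear and quadratic transformations. Finding a counterpart in higher dimension is one of the oldest problems on these groups.

For $n\geqslant 3$ the known answers are negative. Let $k=\bbC$. By the work of {\sc Hudson} \cite{Hu} and {\sc Pan} \cite{Pa}, no set of transformations of bounded degree generates $\Cr_n$. {\sc Blanc}, {\sc Lamy} and {\sc Zimmermann} \cite{BLZ} proved that the linear and de Jonqui\`eres maps do not generate it. For $n\geqslant 4$, {\sc Lin} and {\sc Shinder} \cite{LS} proved the same for involutions.

In their study of Cayley maps, {\sc Lemire}, {\sc Popov} and {\sc Reichstein} \cite[1.5]{LPR} considered the direct limit $\Cr_\infty$ of the groups $\Cr_n$ under the embeddings $f\mapsto f\times\id_{\bbA^1}$; see also \cite{Po}. This is the group in which stable linearization of an action becomes a question of conjugacy. The present paper solves the problem of generators for $\Cr_\infty$. The field $k$ is arbitrary unless we say otherwise.

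\subsection{The Cayley transform.}
Suppose that $\operatorname{char}k\neq 2$. The Cayley transform of the space of square matrices sends $X$ to the solution $Y$ of
\begin{equation}\label{cayley}
(I+X)\,Y=I-X.
\end{equation}
Equation \eqref{cayley} has degree $1$ in $Y$, so $Y$ is a rational function of $X$. It also has degree $1$ in $X$, so $X$ is a rational function of $Y$. Nothing else is needed to see that the map is birational, and the same reasoning applies to a general system of equations of this shape.

\subsection{Definitions, the problem, and examples.}
We call a matrix {\it affine} if its entries are polynomials of degree at most $1$.

\begin{defn}\label{def.bilinear}
An element $\beta\in\Cr_N$ is {\it bilinear} if
\begin{equation}\label{bil}
\beta(x)=A(x)^{-1}b(x),
\end{equation}
where $A$ is an affine $N\times N$-matrix with $\det A\neq0$ and $b$ is an affine column. A {\it quadratic morphism} is an element of $\Cr_N$ whose coordinates are polynomials of degree at most $2$.
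\end{defn}

Both properties are preserved by $\Cr_N\hookrightarrow\Cr_{N+1}$, so they make sense in $\Cr_\infty$. The inverse of a bilinear transformation is bilinear. Moreover, bilinear transformations can be written down at will: the pairs $(A,b)$ for which \eqref{bil} is birational form an explicit dense open subset of the space of all pairs (Lemma~\ref{lem.bil}).

\begin{example}
Invertible affine maps are bilinear, and so are the Cayley transform and the inversion of one coordinate,
\[
\sigma\colon (x_1,x_2,\dots,x_N)\mapsto(1/x_1,x_2,\dots,x_N).\quad\square
\]
\end{example}

\begin{example}
A general pair $(A,b)$ gives the classical determinantal transformation of $\bbP^N$; see \cite[Ch.~7]{Do}. For $N=2$ it is a quadratic transformation of the plane, and for $N=3$ it is the cubo-cubic transformation of space. By Cramer's rule, a bilinear element of $\Cr_N$ has degree at most $N$. \quad$\square$
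\end{example}

\begin{example}\label{ex.not}
The map $f(x_1,x_2)=(x_1,x_2+x_1^3)$ is not bilinear in any $\Cr_N$. Indeed, in a relation $A(x)f(x)=b(x)$ the second column of $A$ is multiplied by a cubic polynomial, while all other terms have degree at most $2$. So this column vanishes. \quad$\square$
\end{example}

\begin{problem}\label{prob}
Which Cremona transformations are products of bilinear ones? Which are products of transformations of degree at most $2$?
\end{problem}

In $\Cr_n(\bbC)$ with $n\geqslant3$, each of the two classes generates a proper subgroup, by the theorem of {\sc Hudson} and {\sc Pan}. In $\Cr_\infty$ the answer is different.

\subsection{Main results.}
Recall that $f\in\Cr_n$ has degree at most $d$ if $f=(P_1/Q,\dots,P_n/Q)$, where $P_j$ and $Q$ are polynomials of degree at most $d$.

\begin{thm}\label{thm1}
Every element of $\Cr_\infty$ is a product of three bilinear transformations. More precisely, suppose that $f\in\Cr_n$ and $f^{-1}$ have degrees at most $d$ and $e$, respectively. Put
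\begin{equation}\label{N}
m=\binom{n+d}{n}\binom{n+e}{n},\qquad
N=nm+n(m-1)\binom{n+m+e-1}{n}.
\end{equation}
Then $f\times\id_{\bbA^{N-n}}$ is a product of three bilinear elements of $\Cr_N$.
\end{thm}

For fixed $n$, the number $N$ is polynomial in $d$ and $e$. Growth of this kind cannot be avoided, since a product of three bilinear elements of $\Cr_N$ has degree at most $N^3$.

\begin{thm}\label{thm2}
Every element of $\Cr_\infty$ is a product of quadratic morphisms and copies of $\sigma$. In particular, it is a product of Cremona transformations of degree at most $2$.
\end{thm}

No inverses are needed in Theorem~\ref{thm2}, and the quadratic morphisms that occur are explicit. They are the invertible affine maps, the maps $(x,v)\mapsto(x,L(x)v)$ with $L$ affine, and the maps
\[
(x,Z)\mapsto\bigl(Zb(x),\,ZA(x)\bigr),\qquad Z\in\Mat_{N\times N},
\]
with $(A,b)$ as in \eqref{bil}.

The closest earlier result that we know is the reduction of degree of {\sc Bass}, {\sc Connell} and {\sc Wright} \cite{BCW}. It simplifies a polynomial map by adding variables and composing with elementary automorphisms. It stops in degree $3$, and it gives no way to tell which of the resulting cubic maps are birational. Two other known ideas lie behind our proofs. One is {\sc Higman}'s linearization of a matrix by enlargement \cite{Hi}. The other is the use of linear syzygies: high truncations of graded modules have them \cite{EG}, and they detect birationality \cite{RS}. The step that we believe to be new is Proposition~\ref{prop.key}. It uses one vector bundle that has a linear frame in each of the two coordinate systems $x$ and $f(x)$, and it shows that every Cremona transformation is induced by a bilinear one through a linear projection.

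We turn to normal subgroups. The group $\Cr_n(\bbC)$ is not simple for $n\geqslant2$; see \cite{CL}, \cite{BLZ}. For $n\geqslant 4$, every group whose cardinality is at most that of $\bbC$ is one of its quotients \cite{BSY}. It is, however, topologically simple \cite{BZ}. For $\Cr_\infty$ the picture resembles that of the stable general linear group \cite{Ba}.

\begin{thm}\label{thm3}
Let $E$ be the commutator subgroup of $\Cr_\infty$, and let $g\neq\id$ be an element of $\Cr_\infty$. Then every element of $E$ is a product of at most $48$ conjugates of $g$ and $g^{-1}$ by elements of $E$. Consequently, $E$ is simple, and the non-trivial normal subgroups of $\Cr_\infty$ are exactly the subgroups that contain $E$.
\end{thm}

So every proper quotient of $\Cr_\infty$ is abelian. The motivic invariant of {\sc Lin} and {\sc Shinder} \cite{LS} gives a homomorphism $c_\infty$ from $\Cr_\infty/E$ to a free abelian group, and it is non-zero for $k=\bbC$; see Subsection~\ref{ss.motivic}. Using Galois lattices we construct further homomorphisms, which show that $c_\infty$ need not be injective.

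\begin{thm}\label{thm4}
{\rm (a)} Every element of $\Cr_\infty/E$ is the class of a bilinear transformation, and also the class of a quadratic morphism.

{\rm (b)} If $k$ has a cyclic extension of prime degree $p\geqslant5$, then the kernel of $c_\infty$ on $\Cr_\infty/E$ has rank at least $(p-3)/2$. In particular, this rank is infinite if $k$ is a finite field or a number field.
\end{thm}

\begin{remark}
Theorems \ref{thm1}--\ref{thm3} are stable statements. They give no generators for $\Cr_n$ with $n$ fixed. Also, we do not compute the abelian group $\Cr_\infty/E$.
\end{remark}

\subsection{Application to families and relations.}
Since bilinear transformations are parametrized by open subsets of affine spaces, Theorem~\ref{thm1} gives free coordinates on all of $\Cr_\infty$. Its proof works over a local ring, and this has the following consequences.

\begin{cor}\label{cor.fam}
{\rm (a)} For all $n,d,e$ there is a family of elements of some $\Cr_N$, parametrized by an open subset of an affine space over $\bbZ$, which contains $f\times\id$ for every field $k$ and every $f\in\Cr_n$ with $\deg f\leqslant d$ and $\deg f^{-1}\leqslant e$.

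{\rm (b)} If $R$ is a local ring and $\mathfrak a$ is a proper ideal, then $\Cr_\infty(R)\to\Cr_\infty(R/\mathfrak a)$ is surjective. Thus, after adding variables, every Cremona transformation over a perfect field of characteristic $p$ lifts to the Witt vectors, and every infinitesimal deformation of a Cremona transformation is unobstructed.

{\rm (c)} The group $\Cr_\infty$ has a presentation with the bilinear transformations as generators and with relations of length at most $7$.
\end{cor}

Part (c) may be compared with {\sc Gizatullin}'s presentation of $\Cr_2$ by relations of length $3$ among linear and quadratic maps \cite{Gi}.

\section{\bf Preliminaries}\label{sect2}

In this section and the next, $R$ is a commutative local ring with maximal ideal $\m$ and residue field $k$. The case $R=k$ suffices for everything except Corollary~\ref{cor.fam}(b).

\subsection{Cremona groups over a local ring.}
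For variables $x=(x_1,\dots,x_n)$, let $R(x)$ be the localization of $R[x]$ at the prime ideal $\m R[x]$. It is a local ring with residue field $k(x)$. So a square matrix over $R(x)$ is invertible if and only if its reduction modulo $\m$ is invertible.

We define $\Cr_n(R)$ as the set of $f\in R(x)^n$ such that $x\mapsto f(x)$ extends to an $R$-automorphism of $R(x)$. It is a group under composition of maps, and $\Cr_n(k)=\Cr_n$. The limit $\Cr_\infty(R)$, the degree, and bilinear elements are defined as before. Denominators, including $\det A$ in \eqref{bil}, are required to be non-zero modulo $\m$.

\subsection{Bilinear systems.}
A {\it bilinear system} of size $N$ is a column $F(X,Y)$ of $N$ polynomials over $R$ that have degree at most $1$ in $X=(X_1,\dots,X_N)$ and degree at most $1$ in $Y=(Y_1,\dots,Y_N)$. It can be written uniquely as
\[
F(X,Y)=A(X)Y-b(X)=A'(Y)X-b'(Y)
\]
with affine $A,b,A',b'$. We call $F$ {\it non-degenerate} if its reduction modulo $\m$ has a zero $(\xi,\eta)$, over some extension of $k$, with $\det A(\xi)\neq0$ and $\det A'(\eta)\neq0$. This means that the polynomial
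\[
\det A(X)^{N+1}\cdot\det A'\bigl(A(X)^{-1}b(X)\bigr)
\]
is non-zero modulo $\m$. Its coefficients are integral polynomials in the coefficients of $F$. Hence the non-degenerate systems are the $R$-points of an open subscheme $\Omega_N$ of the affine space of dimension $N(N+1)^2$ over $\bbZ$. This subscheme contains the system $Y-X$.

\begin{lem}\label{lem.bil}
{\rm (a)} If $F$ is non-degenerate, then $\beta_F(x):=A(x)^{-1}b(x)$ belongs to $\Cr_N(R)$, and its inverse is $y\mapsto A'(y)^{-1}b'(y)$.

{\rm (b)} Let $g\in\Cr_N(R)$. Suppose that $F(x,g(x))=0$ and that $A(x)$ is invertible over $R(x)$. Then $F$ is non-degenerate and $g=\beta_F$.
\end{lem}

\begin{proof}
(a) Put $y=\beta_F(x)$. Modulo $\m$, this map is regular at $\xi$ and takes the value $\eta$ there. So $A'(y)$ is invertible over $R(x)$, and $F(x,y)=0$ gives $x=A'(y)^{-1}b'(y)$. In particular, the reductions of $y_1,\dots,y_N$ generate $k(x)$ and are therefore algebraically independent. Hence $x\mapsto y$ extends to an $R$-endomorphism of $R(x)$. The same holds with the two groups of variables exchanged, and the two endomorphisms are inverse to each other.

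(b) Clearly $g=A^{-1}b$. Differentiating $F(x,g(x))=0$ gives $A'(g(x))+A(x)\,Dg=0$. The Jacobian matrix $Dg$ is invertible because $g$ has an inverse. So $A'(g(x))$ is invertible, and the reduction of $(x,g(x))$ serves as $(\xi,\eta)$.
\end{proof}

\subsection{Gauge transformations.}
For $M\in\GL_r(R(x))$ define $\gamma_M\in\Cr_{n+r}(R)$ by
\[
\gamma_M(x,v)=(x,M(x)v).
\]
We have $\gamma_M\gamma_{M'}=\gamma_{MM'}$ and $\gamma_{M\oplus I}=\gamma_M\times\id$. A {\it gauge transformation} is a map that has this form after a permutation of the coordinates.

\begin{lem}\label{lem.frac}
Let $M\in\GL_r(R(x))$. If $LM=L'$ for affine matrices $L,L'$ with $L$ invertible over $R(x)$, then $\gamma_M$ is bilinear.
\end{lem}

\begin{proof}
The map $(x,v)\mapsto(y,w)=\gamma_M(x,v)$ satisfies
\[
y-x=0,\qquad L(x)w-L'(y)v=0.
\]
These equations have degree at most $1$ in $(x,v)$ and degree at most $1$ in $(y,w)$. The matrix of coefficients of $(y,w)$ is block triangular, with diagonal blocks $I$ and $L(x)$. Now apply Lemma~\ref{lem.bil}(b).
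\end{proof}

\subsection{Linearization of a polynomial.}\label{ss.higman}
For a non-zero multi-index $a\in\bbN^n$, let $i(a)$ be the least $i$ with $a_i>0$. Let $a^-$ be obtained from $a$ by lowering the $i(a)$-th entry by $1$, so that
\[
x^a=x_{i(a)}\,x^{a^-}.
\]

Fix $D\geqslant0$. Put $J=\{a\in\bbN^n\mid |a|\leqslant D\}$, ordered so that $|a|$ is non-decreasing. Let $(\ve_a)$ be the standard basis of $R^J$, and let $\mu$ be the column $(x^a)_{a\in J}$. The next lemma is a form of {\sc Higman}'s trick \cite{Hi}.

\begin{lem}\label{lem.higman}
For every $q\in R[x]$ of degree at most $D$ there is an affine $J\times J$-matrix $C_q$ such that
\[
C_q\,\mu=q\,\ve_0\qquad\text{and}\qquad C_q=T'\diag(q,1,\dots,1)\,T,
\]
where $T$ and $T'$ are unitriangular matrices over $R[x]$.
\end{lem}

\begin{proof}
Let $T$ have $\ve_0^{\sf T}$ as its row $0$, and $\ve_a^{\sf T}-x_{i(a)}\ve_{a^-}^{\sf T}$ as its row $a\neq0$. It is lower unitriangular and $T\mu=\ve_0$. Let $C_q$ be obtained from $T$ by putting the coefficients of $q$ in row $0$. Then $C_q\mu=q\ve_0$. The matrix $C_qT^{-1}$ agrees with the identity outside row $0$, and its first column is $C_q\mu=q\ve_0$. So it has the form $T'\diag(q,1,\dots,1)$ with $T'$ upper unitriangular.
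\end{proof}

\section{\bf Bilinear transformations}\label{sect3}

Fix $f\in\Cr_n(R)$. Put $y=f(x)$ and $\Lambda=R(x)=R(y)$. Write
\begin{equation}\label{PQ}
y_j=P_j(x)/Q(x),\qquad x_i=P'_i(y)/Q'(y),
\end{equation}
where $P_j,Q$ have degree at most $d$, the polynomials $P_i',Q'$ have degree at most $e$, and $Q(x)$, $Q'(y)$ are units of $\Lambda$. Note that $d,e\geqslant1$.

\subsection{A module with two linear frames.}
Consider the index set
\[
\mathcal I=\{(a,b)\in\bbN^n\times\bbN^n\mid |a|\leqslant d,\ |b|\leqslant e\}.
\]
It has $m$ elements, with $m$ as in \eqref{N}. Let $(\ve_{a,b})$ be the standard basis of $\Lambda^{\mathcal I}$, and let $u$ be the row $(x^ay^b)_{(a,b)\in\mathcal I}$. Put
\[
S=\{s\in\Lambda^{\mathcal I}\mid us=0\}.
\]
Since $u_{0,0}=1$, the module $S$ is a direct summand of $\Lambda^{\mathcal I}$, and deleting the coordinate $(0,0)$ is an isomorphism $S\to\Lambda^{m-1}$.

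For a polynomial $H=\sum_aH_aX^a$ over $R$ of degree at most $d$, and for $|b|\leqslant e$, define the {\it constant} vector
\[
H[b]=\textstyle\sum_aH_a\,\ve_{a,b}.
\]
Let $\Phi(X)$ be the affine $m\times(m-1)$-matrix whose column of index $(a,b)\neq(0,0)$ is
\begin{align}
&\ve_{a,b}-X_{i(a)}\,\ve_{a^-,b}&&\text{if }a\neq0,\label{col1}\\
&Q[b]-P_{i(b)}[b^-]&&\text{if }a=0.\label{col2}
\end{align}
Define the affine $m\times(m-1)$-matrix $\Psi(Y)$ in the same way, with the roles of $x$ and $y$ exchanged and with $P_i',Q'$ in place of $P_j,Q$. In particular, if $\delta_j$ denotes the $j$-th unit multi-index, then the column of $\Psi(Y)$ of index $(0,\delta_j)$ is
\begin{equation}\label{col3}
\ve_{0,\delta_j}-Y_j\,\ve_{0,0}.
\end{equation}

\begin{lem}\label{lem.frames}
The columns of $\Phi(x)$ form a basis of $S$, and so do the columns of $\Psi(y)$.
\end{lem}

\begin{proof}
By symmetry it is enough to treat $\Phi(x)$. The row $u$ kills \eqref{col1} at $X=x$. On \eqref{col2} it takes the value $Q(x)y^b-P_{i(b)}(x)y^{b^-}$, which is $0$ by \eqref{PQ}. So the columns lie in $S$.

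Let $\equiv$ denote congruence modulo their $\Lambda$-span. By \eqref{col1} and induction on $|a|$, we have $\ve_{a,b}\equiv x^a\ve_{0,b}$. Hence $H[b]\equiv H(x)\ve_{0,b}$. Now \eqref{col2} gives
\[
Q(x)\,\ve_{0,b}\equiv P_{i(b)}(x)\,\ve_{0,b^-},\qquad\text{that is,}\qquad \ve_{0,b}\equiv y_{i(b)}\,\ve_{0,b^-}.
\]
By induction on $|b|$ we get $\ve_{a,b}\equiv x^ay^b\ve_{0,0}$. Therefore $s\equiv(us)\ve_{0,0}$ for every $s\in\Lambda^{\mathcal I}$, and the columns span $S$. There are $m-1$ of them and $S$ is free of rank $m-1$, so they form a basis.
\end{proof}

It follows that there is a unique $\Theta\in\GL_{m-1}(\Lambda)$ with
\begin{equation}\label{theta}
\Psi(y)=\Phi(x)\,\Theta.
\end{equation}

\subsection{A bilinear transformation lying over $f$.}
Let $v$ be an $(m-1)\times n$-matrix of new variables. Together with $x$ this makes $nm$ variables.

\begin{prop}\label{prop.key}
The element $\beta\in\Cr_{nm}(R)$ defined by
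\[
\beta(x,v)=\bigl(f(x),\,\Theta v\bigr)
\]
is bilinear.
\end{prop}

\begin{proof}
The map $\beta$ is a gauge transformation followed by $f\times\id$, so it belongs to $\Cr_{nm}(R)$. By \eqref{theta}, its coordinates $(y,w)$ satisfy
\begin{equation}\label{main}
\Phi(x)\,w-\Psi(y)\,v=0.
\end{equation}
This is an equality of $m\times n$-matrices, so it consists of $nm$ equations. They have degree at most $1$ in $(x,v)$ and degree at most $1$ in $(y,w)$. By Lemma~\ref{lem.bil}(b), it remains to show that the square matrix of coefficients of $(y,w)$ in \eqref{main} is invertible. We check this modulo $\m$, that is, over the field $k(x,v)$.

Write $\Psi(Y)=\Psi_0+\sum_{l=1}^nY_l\Psi_l$ with constant matrices $\Psi_l$. A vector in the kernel of the matrix of coefficients is a pair $(\eta,\omega)$, where $\eta=(\eta_1,\dots,\eta_n)$ is a row and $\omega$ is an $(m-1)\times n$-matrix, such that
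\begin{equation}\label{ker}
\Phi(x)\,\omega=\textstyle\sum_l\eta_l\,\Psi_l\,v.
\end{equation}
Multiply \eqref{ker} on the left by $u$. Since $u\Phi(x)=0$, we obtain
\[
\eta\,\Delta\,v=0,
\]
where $\Delta$ is the $n\times(m-1)$-matrix over $k(x)$ with rows $u\Psi_1,\dots,u\Psi_n$. By \eqref{col3}, the columns of $\Delta$ of indices $(0,\delta_1),\dots,(0,\delta_n)$ form the matrix $-I_n$. Thus $\Delta$ has rank $n$. The entries of $v$ are independent variables over $k(x)$, so $\det(\Delta v)\neq0$. Hence $\eta=0$.

Now \eqref{ker} reads $\Phi(x)\omega=0$. By Lemma~\ref{lem.frames}, the columns of $\Phi(x)$ are a basis of a direct summand of $\Lambda^{\mathcal I}$, so they remain linearly independent modulo $\m$. Hence $\omega=0$.
\end{proof}

\begin{example}
Let $n=d=e=1$ and $f(x)=1/x$. After ordering the columns suitably, \eqref{main} becomes
\[
xw_1+w_3=yv_1+v_3,\quad w_1=-yv_2,\quad -xw_2=v_1,\quad w_2+w_3=v_2+v_3.
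\]
Eliminating $w$ leaves $(xy-1)(v_1+xv_2)=0$. The first factor gives the graph of $\beta$. The second gives a further component of the solution set, which dominates neither the source nor the target. \quad$\square$
\end{example}

\subsection{Factoring a gauge transformation.}

\begin{prop}\label{prop.gauge}
Let $M\in\GL_r(R(x))$. Suppose that the entries of $M$ have a common denominator $q\notin\m R[x]$, and that $q$ and the numerators have degree at most $D$. Put $s=r\binom{n+D}{n}$. Then $\gamma_M\times\id_{\bbA^s}$ is a product of two bilinear gauge transformations.
\end{prop}

\begin{proof}
We use the notation of Subsection~\ref{ss.higman}. Write $qM=\sum_{a\in J}M_ax^a$ with $M_a\in\Mat_{r\times r}(R)$. Consider the matrices
\[
C=C_q\otimes I_r,\qquad B=\ve_0\otimes I_r,\qquad B'=-(M_a)_{a\in J},
\]
of sizes $s\times s$, $s\times r$ and $r\times s$. The first is affine and the other two are constant. By Lemma~\ref{lem.higman}, the matrix $C$ is invertible over $R(x)$ and $C^{-1}B=q^{-1}\mu\otimes I_r$. Hence
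\[
M=-B'C^{-1}B.
\]
Put
\[
G_1=\begin{bmatrix}I&0\\-C^{-1}B&I\end{bmatrix},\qquad
G_2=\begin{bmatrix}M&0\\C^{-1}B&I\end{bmatrix}.
\]
Then $G_2G_1=M\oplus I_s$, and
\[
\begin{bmatrix}I&0\\B&C\end{bmatrix}G_1=\begin{bmatrix}I&0\\0&C\end{bmatrix},\qquad
\begin{bmatrix}I&B'\\0&C\end{bmatrix}G_2=\begin{bmatrix}0&B'\\B&C\end{bmatrix}.
\]
By Lemma~\ref{lem.frac}, both $\gamma_{G_1}$ and $\gamma_{G_2}$ are bilinear.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}.}\label{ss.proof1}
We prove the theorem over $R$. Let $M$ be the matrix, of size $r=n(m-1)$, of the linear map $w\mapsto\Theta^{-1}w$. Regard its entries as functions of $y$. With $\beta$ as in Proposition~\ref{prop.key}, we have
\begin{equation}\label{fbeta}
f\times\id=\gamma_M\circ\beta\qquad\text{in }\Cr_{nm}(R).
\end{equation}
By Proposition~\ref{prop.gauge}, after adding variables, $\gamma_M$ becomes a product of two bilinear transformations. This gives the three factors.

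It remains to count the variables. Let $\Phi^\circ$ and $\Psi^\circ$ be the square matrices obtained from $\Phi$ and $\Psi$ by deleting the row $(0,0)$. By Lemma~\ref{lem.frames}, $\Psi^\circ(y)$ is invertible, and \eqref{theta} gives
\[
\Theta^{-1}=\frac{\operatorname{adj}\Psi^\circ(y)\cdot Q'(y)\,\Phi^\circ(x)}{Q'(y)\det\Psi^\circ(y)}.
\]
By \eqref{PQ}, the entries of $Q'(y)\Phi^\circ(x)$ are polynomials in $y$ of degree at most $e$. So Proposition~\ref{prop.gauge} applies with $D=m+e-1$. The total number of variables is then the number $N$ in \eqref{N}. \quad$\square$

\section{\bf Quadratic transformations}\label{sect4}

In Sections \ref{sect4}--\ref{sect6} we take $R=k$. Let $\mathcal Q\subset\Cr_\infty$ be the set of all products of quadratic morphisms and copies of $\sigma$. It is closed under multiplication and contains the permutations of the coordinates.

\subsection{From bilinear to quadratic.}

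\begin{prop}\label{prop.quad}
Let $\beta\in\Cr_N$ be bilinear. Then there are gauge transformations $\gamma'$, $\gamma''$ and a quadratic morphism $\kappa$ in $\Cr_{N+N^2}$ such that
\[
\kappa=\gamma''\circ(\beta\times\id)\circ\gamma'.
\]
\end{prop}

\begin{proof}
Write $\beta(x)=A(x)^{-1}b(x)$, and let $Z$ be an $N\times N$-matrix of new variables. Put
\[
\gamma'(x,Z)=\bigl(x,\,ZA(x)\bigr),\qquad \gamma''(y,Z)=(Zy,\,Z).
\]
The first is a gauge transformation over the variables $x$, and the second is a gauge transformation over the variables $Z$. The composite in question is
\[
(x,Z)\mapsto\bigl(x,ZA(x)\bigr)\mapsto\bigl(A(x)^{-1}b(x),ZA(x)\bigr)\mapsto\bigl(Zb(x),ZA(x)\bigr).
\]
It is birational, and its coordinates are polynomials of degree at most $2$.
\end{proof}

\subsection{Gauge transformations as products of quadratic ones.}

\begin{lem}\label{lem.gaugeQ}
Every gauge transformation belongs to $\mathcal Q$.
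\end{lem}

\begin{proof}
Fix $x=(x_1,\dots,x_n)$. Let $\mathcal G$ be the set of $M\in\bigcup_r\GL_r(k(x))$ with $\gamma_M\in\mathcal Q$, where $M$ is identified with $M\oplus1$. This set is closed under multiplication. It contains every invertible affine matrix $L$, since $\gamma_L$ is a quadratic morphism. Denote by $d_i(a)$ the diagonal matrix with $a$ in position $i$ and $1$ elsewhere, and by $e_{ij}(a)$ the elementary matrix with $a$ in position $(i,j)$.

Conjugating by the inversion of the coordinate $v_i$ shows that
\begin{equation}\label{inv}
d_i(a)\in\mathcal G\ \Longrightarrow\ d_i(a^{-1})\in\mathcal G.
\end{equation}
As $d_i(x_l)\in\mathcal G$ for all $l$, it follows that $d_i(a)^{\pm1}\in\mathcal G$ for every monomial $a$. For $\lambda\in k$ we have
\begin{equation}\label{elem}
e_{ij}(\lambda a)=d_i(a)\,e_{ij}(\lambda)\,d_i(a^{-1}).
\end{equation}
So $\mathcal G$ contains $e_{ij}(P)$ for all $P\in k[x]$, and hence all unitriangular matrices over $k[x]$.

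Let $q\in k[x]$ be non-zero. By Lemma~\ref{lem.higman}, $d_1(q)=T'^{-1}C_qT^{-1}\in\mathcal G$. By \eqref{inv}, we get $d_i(a)\in\mathcal G$ for all $a\in k(x)^*$. By \eqref{elem}, we get $e_{ij}(a)\in\mathcal G$ as well. Every invertible matrix over the field $k(x)$ is a product of diagonal and elementary ones.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}.}
Let $f\in\Cr_\infty$. By \eqref{fbeta} and Proposition~\ref{prop.quad},
\begin{equation}\label{fkappa}
f=\gamma_M\circ(\gamma'')^{-1}\circ\kappa\circ(\gamma')^{-1},
\end{equation}
where $\kappa$ is a quadratic morphism and the other three factors are gauge transformations. By Lemma~\ref{lem.gaugeQ}, $f\in\mathcal Q$.

Finally, $\sigma=(1/x_1,\,x_1x_2/x_1,\dots,x_1x_N/x_1)$ has degree at most $2$ in every $\Cr_N$. \quad$\square$

\section{\bf Normal subgroups}\label{sect5}

We write $[g,h]=ghg^{-1}h^{-1}$. The arguments of Subsection~\ref{ss.blocks} are the standard ones for groups that contain many commuting copies of a subgroup; cf.\,\cite{Ba}, \cite{DV}, \cite{BIP}. What is particular to the Cremona group is Lemma~\ref{lem.trans}.

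\subsection{Blocks of variables.}\label{ss.blocks}

\begin{lem}\label{lem.comm}
{\rm (a)} Two elements that are conjugate in $\Cr_\infty$ are conjugate by an element of $E$.

{\rm (b)} Every element of $E$ is a product of two commutators.
\end{lem}

\begin{proof}
(a) Let $g,h\in\Cr_n$, and let $s$ exchange the two factors of $\bbA^n\times\bbA^n$. Then $h\times h^{-1}=[h\times\id,s]$ lies in $E$, and it conjugates $g\times\id$ to $hgh^{-1}\times\id$.

(b) Let $g=c_1\cdots c_r$, where each $c_i$ is a commutator in $\Cr_n$. We work on $(\bbA^n)^{r+1}$. The element $h=\id\times c_1\times\dots\times c_r$ is a commutator. Put $z_i=c_{i+1}\cdots c_r$ for $0\leqslant i\leqslant r$, so that $z_0=g$ and $z_r=\id$. Let $z=z_0\times\dots\times z_r$, and let $\rho$ be the cyclic permutation of the factors for which $\rho z\rho^{-1}=z_r\times z_0\times\dots\times z_{r-1}$. Then
\[
[z,\rho]=g\times c_1^{-1}\times\dots\times c_r^{-1}.
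\]
Hence $g\times\id=[z,\rho]\,h$.
\end{proof}

\subsection{Translations.}
Let $t\in\Cr_1$ be the translation $x_1\mapsto x_1+1$. For $a\in k(x)$, put
\[
t_a(x,v)=(x,v+a(x)),
\]
where $v$ is a single variable. If $a\neq0$, the gauge transformation $(x,v)\mapsto(x,a(x)v)$ conjugates $t_1$ to $t_a$. So $t_a$ is conjugate to $t$ in $\Cr_\infty$.

\begin{lem}\label{lem.trans}
{\rm (a)} For every $g\neq\id$ in $\Cr_\infty$, the translation $t$ is the product of a conjugate of $g$ and a conjugate of $g^{-1}$.

{\rm (b)} For every $n$, the map $w\colon(x,x')\mapsto(x',-x)$ of $\bbA^n\times\bbA^n$ is a product of three conjugates of $t$.
\end{lem}

\begin{proof}
(a) Let $g\in\Cr_n$. Choose $a\in k(x)$ with $a\circ g^{-1}\neq a$. We have $gt_ag^{-1}=t_{a\circ g^{-1}}$. Therefore $[g,t_a]=t_{a\circ g^{-1}-a}$, and this element is conjugate to $t$.

(b) Let $\lambda=\pm1$. Consider the shear $(x,x')\mapsto(x,x'+\lambda x)$ in the coordinates
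\[
x_1,\dots,x_n,\qquad v_1=\frac{x_1'}{\lambda x_1},\qquad v_i=\frac{x_i'}{\lambda x_i}-v_1\quad(2\leqslant i\leqslant n).
\]
It sends $v_1$ to $v_1+1$ and fixes the other coordinates. So it is conjugate to $t$. The claim now follows from the identity
\[
\begin{bmatrix}0&I\\-I&0\end{bmatrix}=
\begin{bmatrix}I&I\\0&I\end{bmatrix}
\begin{bmatrix}I&0\\-I&I\end{bmatrix}
\begin{bmatrix}I&I\\0&I\end{bmatrix}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm3}.}
Let $h,h'\in\Cr_n$, and let $w$ be as in Lemma~\ref{lem.trans}(b). The element $wh^{-1}w^{-1}$ acts only on the second block of $n$ variables, so it commutes with $h$ and $h'$. Hence
\[
[h,h']=\bigl[[h,w],h'\bigr].
\]
The right-hand side is a product of four conjugates of $w^{\pm1}$. By Lemmas~\ref{lem.comm}(b) and \ref{lem.trans}, every element of $E$ is therefore a product of $2\cdot4\cdot3\cdot2=48$ conjugates of $g^{\pm1}$. By Lemma~\ref{lem.comm}(a), the conjugating elements can be taken in $E$.

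It follows that every non-trivial subgroup of $\Cr_\infty$ normalized by $E$ contains $E$. Also $E$ is non-trivial, since $t\in E$ by the proof of Lemma~\ref{lem.trans}(a). The remaining assertions follow. \quad$\square$

\section{\bf The abelian quotient}\label{sect6}

\subsection{Proof of Theorem~\ref{thm4}(a).}
By \eqref{fbeta} and \eqref{fkappa}, it is enough to show that $E$ contains every gauge transformation $\gamma_M$. We may assume that $M=e_{ij}(a)$ or $M=d_1(a)$ with $a\in k(x)^*$. In the first case $\gamma_M$ is conjugate to $t\in E$. In the second case, consider the map
\[
(x,v_1,v_2)\mapsto(x,av_1,av_2).
\]
It is a product of two conjugates of $\gamma_M$. In the coordinates $x,v_1,v_2/v_1$ it is equal to $\gamma_M$. So the class of $\gamma_M$ in the abelian group $\Cr_\infty/E$ equals its own square, and is trivial. \quad$\square$

\subsection{The motivic invariant.}\label{ss.motivic}
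Let $f\in\Cr_n$ restrict to an isomorphism $U\to U'$ of dense open subsets of $\bbA^n$. {\sc Lin} and {\sc Shinder} \cite{LS} put
\[
c(f)=\sum_{H'\subset\bbA^n\setminus U'}[H']-\sum_{H\subset\bbA^n\setminus U}[H].
\]
Here $H$ and $H'$ run over prime divisors, and the brackets denote birational classes. They show that $c$ is a homomorphism to the free abelian group on these classes.

Replacing $f$ by $f\times\id$ multiplies each divisor by $\bbA^1$. So, on passing to stable birational classes, we obtain a homomorphism $c_\infty$ defined on $\Cr_\infty/E$. For $k=\bbC$, the transformation of $\bbP^4$ found by {\sc Hassett} and {\sc Lai} \cite{HL} has $c_\infty=[\Sigma]-[\Sigma']$, where $\Sigma$ and $\Sigma'$ are non-isomorphic K3 surfaces; see \cite{LS}. Such surfaces are not stably birational, so $E\neq\Cr_\infty$ in this case.

\begin{remark}
In Theorem~\ref{thm2} one cannot ask that the inverses of the factors have degree at most $2$ as well. Indeed, {\sc Pirio} and {\sc Russo} \cite{PR} proved that a complex Cremona transformation of bidegree $(2,2)$ is an involution up to composition with projective linear maps. So $c_\infty$ vanishes on it.
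\end{remark}

\subsection{The torsion of a Cremona transformation.}
The following construction is modelled on Reidemeister and Whitehead torsion; cf.\,\cite{Mi}. Let $L/k$ be a cyclic extension with group $\Gamma$, and let $\chi\colon\Gamma\to\bbC^*$ be a character.

For a finite $\Gamma$-set $\mathcal D$, give $\bbC[\mathcal D]$ the Hermitian metric in which $\mathcal D$ is an orthonormal basis. Let $\bbC[\mathcal D]_\chi$ be the $\chi$-eigenspace of $\Gamma$, with the induced metric.

For a dense open subset $U\subset\bbA^n$ defined over $k$, let $\mathcal D(U)$ be the finite $\Gamma$-set of prime divisors of $\bbA^n_L$ that do not meet $U_L$. As $L[x]$ is factorial, taking divisors is an isomorphism of $\Gamma$-lattices
\[
L[U]^*/L^*\simeq\bbZ[\mathcal D(U)].
\]
If $f\in\Cr_n$ restricts to an isomorphism $U\to U'$, it therefore induces an isomorphism
\begin{equation}\label{tors}
f^*\colon\bbC[\mathcal D(U')]_\chi\longrightarrow\bbC[\mathcal D(U)]_\chi.
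\end{equation}

\begin{defn}
The {\it torsion} $\tau_\chi(f)\in\bbR_{>0}$ is the absolute value of the determinant of \eqref{tors} with respect to orthonormal bases.
\end{defn}

\begin{lem}\label{lem.tors}
The number $\tau_\chi(f)$ does not depend on $U$, and $\tau_\chi$ is a homomorphism $\Cr_\infty\to\bbR_{>0}$.
\end{lem}

\begin{proof}
Let $U_1\subset U$ be a smaller dense open subset, and put $U_1'=f(U_1)$. Then
\[
\mathcal D(U_1)=\mathcal D(U)\sqcup\mathcal E,\qquad \mathcal D(U_1')=\mathcal D(U')\sqcup\mathcal E',
\]
where $\mathcal E$ and $\mathcal E'$ consist of divisors that meet $U_L$ and $U'_L$, respectively. The isomorphism $U\to U'$ gives a $\Gamma$-bijection between $\mathcal E$ and $\mathcal E'$. The map \eqref{tors} for $U_1$ is block triangular with respect to these orthogonal decompositions. One diagonal block is the map \eqref{tors} for $U$. The other is induced by the bijection, so it is an isometry. This proves the first claim.

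For two maps $f$ and $g$, choose open sets such that $g\colon U\to U'$ and $f\colon U'\to U''$ are isomorphisms. Then $\tau_\chi(fg)=\tau_\chi(f)\tau_\chi(g)$ by multiplicativity of the determinant. Finally, $\mathcal D(U\times\bbA^1)=\mathcal D(U)$, so $\tau_\chi(f\times\id)=\tau_\chi(f)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm4}(b).}
Let $\Gamma$ have order $p$. The torus $U=\mathrm R_{L/k}\mathbf G_m$ is an open subset of the affine space $\mathrm R_{L/k}\bbA^1\simeq\bbA^p$. The set $\mathcal D(U)$ is a single free $\Gamma$-orbit, and $\bbZ[\mathcal D(U)]\simeq\bbZ[\Gamma]$ is the character lattice of $U$.

Every unit $\epsilon\in\bbZ[\Gamma]^*$ acts on this lattice, and so defines an automorphism $f_\epsilon$ of the torus $U$. This gives a homomorphism $\bbZ[\Gamma]^*\to\Cr_p$. Since $f_\epsilon$ maps $U$ isomorphically onto itself,
\[
c(f_\epsilon)=0\qquad\text{and}\qquad\tau_\chi(f_\epsilon)=|\chi(\epsilon)|.
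\]
Suppose that $f_\epsilon\in E$. Then $|\chi(\epsilon)|=1$ for all $\chi$, by Lemma~\ref{lem.tors}. By Kronecker's theorem, every $\chi(\epsilon)$ is a root of unity, so $\epsilon$ has finite order.

Thus $\bbZ[\Gamma]^*\to\Cr_\infty/E$ has torsion kernel, and its image is killed by $c_\infty$. The ring $\bbZ[\Gamma]$ is an order in $\bbQ\times\bbQ(e^{2\pi i/p})$. By Dirichlet's theorem its unit group has rank $(p-3)/2$, which proves the first assertion. The second follows because finite fields and number fields have cyclic extensions of every prime degree. \quad$\square$

\begin{example}
Let $p=5$ and let $\theta$ generate $\Gamma$. The element $\theta+\theta^{-1}-1$ is a unit, with inverse $\theta^2+\theta^{-2}-1$. It gives the Cremona transformation
\[
z\mapsto\theta(z)\,\theta^{-1}(z)/z
\]
of the $5$-dimensional $k$-vector space $L$. For $\chi(\theta)=e^{2\pi i/5}$ its torsion is $(3-\sqrt5)/2$. So it is not a product of elements of finite order in any $\Cr_N$, although its motivic invariant is zero. \quad$\square$
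\end{example}

\section{\bf Families, relations, and open questions}\label{sect7}

\subsection{Proof of Corollary~\ref{cor.fam}.}
(a) Let $N$ be given by \eqref{N}. By Theorem~\ref{thm1} and Lemma~\ref{lem.bil}, the family
\[
(F_1,F_2,F_3)\mapsto\beta_{F_1}\beta_{F_2}\beta_{F_3},
\]
parametrized by $\Omega_N\times\Omega_N\times\Omega_N$, has the required property.

(b) In Subsection~\ref{ss.proof1}, Theorem~\ref{thm1} was proved over any local ring, in particular over $R/\mathfrak a$. So it is enough to lift an element $\beta_F$ with $F\in\Omega_N(R/\mathfrak a)$. Lift the coefficients of $F$ to $R$ in any way. The resulting system $\widetilde F$ is non-degenerate, because this condition depends only on the reduction modulo $\m$. By Lemma~\ref{lem.bil}(a), $\beta_{\widetilde F}$ lies in $\Cr_N(R)$, and it reduces to $\beta_F$.

(c) Let $\widetilde G$ be the group with one generator for each bilinear element of $\Cr_\infty$, subject to all relations of length at most $7$ that hold in $\Cr_\infty$. It maps onto $\Cr_\infty$. The inverse of a generator is a generator, by Lemma~\ref{lem.bil}. By Theorem~\ref{thm1}, a product of four generators is equal in $\widetilde G$ to a product of three. So every element of $\widetilde G$ is a product of at most three generators. If such a product is trivial in $\Cr_\infty$, it is one of the defining relations. Hence $\widetilde G\to\Cr_\infty$ is injective. \quad$\square$

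\subsection{Open questions.}
By Example~\ref{ex.not}, the number three in Theorem~\ref{thm1} cannot be replaced by one.

\begin{question}
Is every element of $\Cr_\infty$ a product of two bilinear transformations?
\end{question}

The torsion $\tau_\chi$ is trivial when $k$ is algebraically closed, and the following remains open.

\begin{problem}
Determine the group $\Cr_\infty/E$. In particular, is $c_\infty$ injective on it for $k=\bbC$?
\end{problem}

\end{document}
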